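# A proof of the Faudree–Lehel conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The irregularity strength $s(G)$ is the least $k$ for which the edges of $G$ can be given weights in $\{1,\dots,k\}$ so that all weighted degrees are distinct. In 1987 Faudree and Lehel conjectured that $s(G)\le n/d+C$ for every $d$-regular graph on $n$ vertices with $d\ge2$, where $C$ is an absolute constant. This was known for $d=2$ and for $d\ge n^{0.8+\epsilon}$. We prove the conjecture by showing that $s(G)\le\lceil n/d\rceil+10$ whenever $n$ is large and $3\le d\le n^{0.81}$.

## 1. Introduction

Graphs are finite and simple, and need not be connected. For an edge weighting $w$, the *sum* at a vertex $v$ is $w(v)=\sum_{e\ni v}w(e)$. The weighting is *irregular* if all sums are distinct. The irregularity strength was introduced by Chartrand et al. [4]. If $G$ is $d$-regular on $n$ vertices, counting the possible sums gives $s(G)\ge (n+d-1)/d$. Faudree and Lehel [5] conjectured that this is sharp up to an absolute additive constant. The question is also attributed to Jacobson; see [13].

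**Previous results.** Let $G$ be $d$-regular with $d\ge 2$.

- Faudree and Lehel [5] proved $s(G)\le\lceil n/2\rceil+9$.
- Frieze, Gould, Karoński and Pfender [8] proved $s(G)=O(n/d)$ for $d\le\sqrt n$. Przybyło [11] extended this to all $d$, and Kalkowski, Karoński and Pfender [9] obtained $6\lceil n/d\rceil$.
- Przybyło [12] proved $s(G)\le(1+o(1))n/d$ for all but extreme degrees.
- The strongest results are due to Przybyło and Wei [13, 14]. For each fixed $\beta\in(0,1/4)$ they proved $s(G)<\frac nd(1+C_\beta d^{-\beta})+28$, and
$$s(G)<n/d+28\quad\text{if } d^{1+\beta}\ge n\text{ and } d\ge d_0(\beta).\tag{1}$$

For fixed $d\ge3$, these bounds do not even give $s(G)=(1+o(1))n/d$. Our new result covers the whole remaining range.

**Theorem 1.** *There is an absolute constant $n_0$ such that every $d$-regular graph $G$ on $n\ge n_0$ vertices with $3\le d\le n^{0.81}$ satisfies $s(G)\le\lceil n/d\rceil+10$.*

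**Corollary 2 (the Faudree–Lehel conjecture).** *There is an absolute constant $C$ such that $s(G)\le n/d+C$ for every $d$-regular graph on $n$ vertices with $d\ge2$. For all sufficiently large $n$ one may take $C=28$.*

*Proof.* For large $n$, use [5] if $d=2$, Theorem 1 if $3\le d\le n^{0.81}$, and (1) with $\beta=0.24$ otherwise. For bounded $n$, use [5]. ∎

We have not optimized the constants. We do not treat the stronger conjecture in which $d$ is the minimum degree of an arbitrary graph.

**Method.** We follow the strategy that Cao, Tang and Wu [3] used for the Alon–Wei problem on degree frequencies. They start from the random threshold graph of [8], whose degree distribution is exactly uniform in expectation. They then remove the random error exactly, using local moves whose supply exceeds the demand.

Here each sum may be used only once, so different moves are needed. For small $d$ (Section 2), we use edges whose end sums have a prescribed difference and can be slid into gaps. For large $d$ (Sections 3 and 4), we use moves that exchange two sums and thereby transfer error, even between components. Assigning targets by rank and pushing errors onto a small set are ideas from [12, 13]. Corrections directed toward the middle degree also appear in [10].

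**Tools.** Throughout, $G=(V,E)$ is $d$-regular, $n$ is large, and all estimates are uniform in $G$ and $d$. Adding a constant to every edge weight preserves irregularity. We use the standard inequalities of Chernoff (also for hypergeometric variables), Hoeffding, Bernstein, McDiarmid and Dvoretzky–Kiefer–Wolfowitz (DKW), and the following facts.

- **Vizing's theorem [15].** A loopless multigraph with maximum degree $\Delta$ and maximum multiplicity $\mu$ has a proper edge colouring with $\Delta+\mu$ colours.
- **Rounding.** Real edge weights can each be rounded to their floor or ceiling so that every sum changes by at most $2$ (Beck–Fiala [2]). In a bipartite graph every sum can be made to change by less than $1$, by total unimodularity.
- **Finner's inequality [6].** If $Y_i\ge0$ are functions of independent variables, each of which affects at most $r$ of the $Y_i$, then $\mathbb E\prod Y_i\le\prod(\mathbb E Y_i^r)^{1/r}$.

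## 2. Small degrees

**Proposition 3.** *If $3\le d\le e^{\sqrt{\log n}}$, then $G$ has an irregular weighting with integer weights in $[0,K]$, where $K=\lceil n/d\rceil+9$.*

In this section $d=n^{o(1)}$, and intervals of sums are intervals of integers. Put
$$m=\lfloor n^{0.1}\rfloor,\quad L=\lfloor K/m\rfloor,\quad \eta=n^{-0.01},\quad Z=\lfloor n^{0.03}\rfloor,\quad \ell=2\lfloor n^{0.4}\rfloor .$$
Thus $L=n^{0.9-o(1)}$ and $0\le K-mL<m$. For $0\le a<d$, *row* $a$ is the interval $[aK,(a+1)K)$. The *cells* are the intervals $[iL-L/2,\,iL+L/2)$. Only $n^{0.1+o(1)}$ cells meet the rows.

### 2.1. Pairs and singles

The bipartite double cover of $G$ has a perfect matching. Hence $G$ has a spanning subgraph whose components are edges and odd cycles. Choose one with as many edge components as possible, and call these *dimers*.

An edge joining two of the odd cycles would let us replace both cycles by dimers. A chord would let us replace its cycle by a shorter odd cycle and at least one dimer. So each cycle vertex has $d-2$ neighbours in dimers. If $n'$ vertices lie in dimers, then $(d-2)(n-n')\le dn'$, whence $n'\ge n/4$.

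In each odd cycle choose one vertex, called a *single*, and split the remaining path into disjoint edges. These edges and the dimers are the *pairs*. We have two operations, neither of which affects any other sum.

- We can *slide* a pair: changing its weight adds the same integer to both its sums.
- We can change the sum of a single by $2x$, by adding $x,-x,\dots,x$ around its cycle.

Let $F$ consist of all pairs and one cycle edge at each single, called its *link*. The components of $F$ are edges and three-vertex paths.

Fix a maximal family $\mathcal P$ of dimers at pairwise distance at least $4$. Then $\gamma:=|\mathcal P|/(dn)=n^{-o(1)}$, and no pair is adjacent to two members of $\mathcal P$.

### 2.2. A random weighting

Choose independent uniform labels $X_v\in[0,1]$. Let $H$ consist of the edges $uv\notin F$ with $X_u+X_v\ge1$. Give the edges of $H$ weight $K$, and the other edges outside $F$ weight $0$.

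For the middle vertex $c$ of each three-vertex path of $F$, choose a bit $B_c$ that equals $1$ with probability $X_c$. The *level* of $c$ is $a(c)=d_H(c)+B_c$. Every other vertex has level $a(v)=d_H(v)$. Given $X_v$, the level has law $\mathrm{Bin}(d-1,X_v)$, so each level is uniform on $\{0,\dots,d-1\}$. If $v$ is an end of the path with middle vertex $c$, then $B_c$ is a fair bit independent of $a(v)$.

For each component of $F$, choose $j$ independently and uniformly from $J=\mathbb Z\cap[\eta m,(1-\eta)m]$. An edge component gets weight $jL$. The two edges of a path with middle vertex $c$ get weights
$$\lfloor (B_cm+j)/2\rfloor L\quad\text{and}\quad\lceil (B_cm+j)/2\rceil L .$$

Call $pq\in\mathcal P$ a *filler of level $a$* if $a(p)=a(q)=a$. Given the labels of the common neighbours of $p$ and $q$, their levels are independent and identically distributed. By Cauchy–Schwarz,
$$\Pr(pq\text{ is a filler of level }a)\ge d^{-2}.\tag{2}$$
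Independently give each member of $\mathcal P$ one of the following roles.

| Role | Probability | Difference $b$ |
|---|---|---|
| wrap | $n^{-0.02}$ | $2$ |
| jumper | $n^{-0.3}$ | $\ell+1$ |
| up-domino | half of the remainder | $1$ |
| down-domino | half of the remainder | $1$ |

To move an edge outside $F$ *inward* means to decrease its weight if it is in $H$, and to increase it otherwise.

Give each non-filler pair $uv$ a *lever*: an edge outside $F$ from $u$ or $v$ to a vertex in no filler. Suppose there is no such edge. Then $uv$ is a dimer whose other neighbours all lie in one filler $pq$, so these four vertices form a component $K_4$. In this case the lever consists of both $up$ and $uq$. These two edges are both in $H$ or both outside $H$, because $p$ and $q$ have nested $H$-neighbourhoods of equal size.

In all cases, moving a lever inward by $x$ changes one sum of its pair by $\pm x$ or $\pm2x$, and leaves the other unchanged. It preserves the difference of the two sums of every filler.

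Make the following modifications. All choices of edges, including levers, follow a fixed ordering of $E$.

1. For an up-domino of level less than $d-1$, move one edge outside $F\cup H$ at each end inward by $L$. For a down-domino of positive level, do the same with one edge of $H$ at each end.
2. For each filler, move one edge outside $F$ at one end inward by $b$. Its sums now differ by exactly $b$.
3. Move every edge outside $F$ on the chosen odd cycles inward by $2L$.
4. For each non-filler pair, choose $z\in\{0,\dots,Z-1\}$ independently and uniformly, and move its lever inward by $zL$.

Call a filler *quiet* if modification 4 does not change its sums. Given the labels and roles, this has probability at least $1/Z$.

The modifications do not depend on the variables $j$, and they change each sum by at most $n^{0.93+o(1)}$. Thus $w(v)$ lies in row $a(v)$, at distance at least $\eta K/3$ from its ends. For an end of a three-vertex path, $w(v)$ lies in the half of that row specified by $B_c$, with the same margin. We say that $v$ *belongs to* the cell containing $w(v)$.

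**Lemma 4.** *The random choices can be fixed so that:*

*(a) at most $(1-\gamma)L$ non-filler vertices belong to any cell;*

*(b) for any two cells, possibly equal, at most $n^{0.87+o(1)}$ non-filler pairs join them;*

*(c) each level has $n^{0.98+o(1)}$ wraps, $n^{0.7+o(1)}$ jumpers, and at least $n^{0.97-o(1)}$ quiet dominoes of each kind;*

*(d) for each $a$, the number of vertices of level less than $a$ is $aK+O(n^{0.61})$.*

*Proof.* Each count is a function of $O(n)$ independent variables, each of which changes it by at most $d^{O(1)}$. By McDiarmid's inequality, with high probability all the counts are within $n^{0.6}$ of their means. This gives (d) and, using (2), also (c).

For (a), fix a cell. Membership in it determines the level $a$. If $v$ is not an end of a three-vertex path, then, given all other choices, at most one value of its variable $j$ puts $v$ in the cell. If $v$ is such an end, at most two values do, but the fair bit $B_c$ is also prescribed. In both cases, the probability that $v$ is a non-filler vertex of the cell is at most
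$$\Pr(a(v)=a,\ v\text{ is in no filler})/|J|.$$
By (2), the expected count is at most $(1-2\gamma)n/(d|J|)\le(1-3\gamma/2)L$.

For (b), fix a non-filler pair and condition on everything except its own $j$ and $z$. The cell of the end not on its lever determines $j$ up to two choices. The other cell then determines $z$. So the expected count is $O(n/(mZ))=O(n^{0.87})$. ∎

We make two further small changes. First add $0$ or $1$ to each link so that, in each cell, the numbers of singles with odd and with even sums differ by at most one.

Next, go through the non-filler pairs, moving each lever inward by $0$, $4$ or $8$. A lever affects the differences of at most two pairs. For each of them, at most one choice gives a difference in $\{-1,0,1\}$, and we avoid these choices. Afterwards the two sums of every non-filler pair differ by at least $2$. The sums of a filler have changed by at most $8$.

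No vertex has changed cell. Every sum is within $n^{0.11}$ of a multiple of $L$, except at the ends of edges moved by $\ell+1$. There are at most $n^{0.7+o(1)}$ exceptional sums, and each is within $2\ell$ of a multiple of $L$.

### 2.3. Placing the non-filler vertices

We give the non-filler vertices distinct sums, each inside its own cell. Divide all cells in the same way. The first $\lfloor n^{0.88}\rfloor$ integers form the *zone*. They are followed by as many *slots* of length $\ell+2\lfloor n^{0.2}\rfloor$ as fit. There are at least $(1-\gamma/2)L/\ell$ slots. The middle $\ell$ integers of a slot form its *core*.

Consider the non-filler pairs that join different cells and have no exceptional sum. Classify them by their two cells and the difference of their sums. There are at most $n^{0.31+o(1)}$ classes. Divide each class into *bundles* of $\ell$ pairs, leaving at most $n^{0.71+o(1)}$ pairs over in total.

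Regard the bundles as edges of a loopless multigraph on the cells. By Lemma 4, its maximum degree is at most $(1-\gamma)L/\ell$ and its multiplicity is at most $n^{0.87+o(1)}/\ell$. By Vizing's theorem, it can be properly edge-coloured by the slot numbers.

For a bundle of colour $i$, slide its pairs so that their smaller sums fill the core of slot $i$ in their cell. Their larger sums then fill an interval displaced by at most $2n^{0.11}$ from the core of slot $i$ in the other cell.

In each cell, group all but at most $\ell$ of the singles into sets with $\ell/2$ odd sums and $\ell/2$ even sums. Move each set onto the core of an unused slot. Lemma 4(a) guarantees enough slots.

Call the intervals of length $\ell$ filled so far *runs*. Each run is at distance at least $n^{0.2}/2$ from all other runs and all zones.

At most $n^{0.87+o(1)}$ non-filler vertices remain in each cell. Place them greedily in the zones, so that no two of their sums are equal or consecutive. This is possible because a remaining pair or single has at least $n^{0.88}/3$ positions within the relevant zones, and each vertex already placed there excludes at most six. These sums are *isolated*, meaning that both adjacent integers are unoccupied. There are at most $n^{0.97+o(1)}$ of them.

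Each edge weight has changed by at most $2L$ in this subsection, and only pairs and cycle edges have changed. Edges of $F$ had a margin of order $\eta K$, and the other cycle edges had margin $2L$. So all weights remain in $[0,K]$. No placed sum is within $\eta K/4$ of a multiple of $K$.

### 2.4. Placing the fillers

Let $\Omega=[10,dK-10]$. An integer of $\Omega$ is *free* if it is not the sum of a vertex already placed. Choosing the weight of a filler in $[0,K]$ allows the following placements for a filler of level $a$.

- Any filler can occupy any two integers with its difference $b$ in
$$I_a=[aK+n^{0.94},\ (a+1)K-n^{0.94}].$$
- A quiet down-domino can occupy any two consecutive integers of $\Omega\cap[aK-L/2,\ aK+K/2]$.
- A quiet up-domino can occupy any two consecutive integers of $\Omega\cap[aK+K/2,\ (a+1)K+L/2]$.

For the last two statements, note that the other edges at an end of a quiet down-domino have total weight within $9$ of $\max(aK-L,0)$. For a quiet up-domino the total is within $9$ of $\min(aK+L,(d-1)K)$.

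*Jumpers.* Go through the runs from left to right. If a run has an odd number of free integers to its left, extend it by placing a jumper of its row's level on the two adjacent integers. There are at most $n/\ell\le n^{0.6}$ runs, so there are enough jumpers.

Place the unused jumpers of level $a$ greedily on isolated integers in $[aK+\eta K/8,\ aK+\eta K/6]$. This interval contains no run. Hence every run now has an even number of free integers to its left.

*Wraps.* Group the free integers into consecutive *couples*, discarding the last integer if necessary. No couple straddles a run. Thus every couple is *short*, with difference $1$, or *long*, with difference $2$. A long couple surrounds an isolated sum. So there are at most $n^{0.97+o(1)}$ long couples, each lying in some $I_a$.

Two short couples $\{t,t+1\},\{t+2,t+3\}$ can be replaced by the long couples $\{t,t+2\},\{t+1,t+3\}$. The free interval $[aK+\eta K/5,\ aK+\eta K/4)$ allows $n^{0.99-o(1)}$ such replacements. By Lemma 4(c), we can make the number of long couples in row $a$ equal to the number of wraps of level $a$, or larger by one. Place the wraps on these couples.

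*Dominoes.* At most $2d+1$ free integers now lie outside short couples. Since
$$|\Omega|=dK-19\ge n+9d-19\ge n+2d+1,$$
there are at least as many short couples as dominoes. Allot the short couples from left to right: first one for each domino of level $0$, then one for each domino of level $1$, and so on.

Every placed vertex lies in the row of its level. By Lemma 4(d), the number of short couples below $aK$ therefore differs by $O(n^{0.61})$ from the number of dominoes of level less than $a$. For $0<a<d$, all integers within $\eta K/9$ of $aK$ lie in short couples. Hence the couples allotted to level $a$ lie in
$$\Omega\cap[aK-n^{0.62},\ (a+1)K+n^{0.62}].$$

At each end, at most $n^{0.95}$ of these couples are not contained in $I_a$. By Lemma 4(c), we can fill those at the lower end with quiet down-dominoes and those at the upper end with quiet up-dominoes. The remaining dominoes fill the remaining allotted couples. All sums are now distinct, proving Proposition 3. ∎

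## 3. The threshold graph for large degrees

The notation of Section 2 is no longer in force. For the rest of the paper assume $e^{\sqrt{\log n}}\le d\le n^{0.81}$, and put
$$\lambda=\log n,\quad\kappa=n/d,\quad\Lambda=d^{1/50},\quad\varepsilon=d^{-1/200},\quad\delta=d^{-1/400}.$$
Then $\lambda=d^{o(1)}$ and $\kappa\ge d^{0.23}$. The notation $\widetilde O$ hides an absolute power of $\lambda$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $e^{-\Omega(\Lambda)}$. The intersection of $n^{O(1)}$ such events also holds w.o.p.

Choose independent uniform labels $X_v\in[0,1]$, and let $H$ consist of all edges $uv$ with $X_u+X_v\ge1$. Write $D(v)=d_H(v)$, which is uniform on $\{0,\dots,d\}$. For $0\le j\le d$ put
$$R_j=\{v:D(v)=j\},\qquad g(j)=|\{v:D(v)<j\}|-\frac{nj}{d+1}.$$
Let $\bar g$ be the average of $g(0),\dots,g(d)$.

Let $Q_1(v)<\dots<Q_d(v)$ be the numbers $1-X_u$ for $u\in N(v)$, and set $Q_0=0$, $Q_{d+1}=1$. If $X_v$ were replaced by $x$, the degree $D_v(x)$ of $v$ would be $j$ exactly when $Q_j\le x<Q_{j+1}$.

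The spacings $q_j(v)=Q_{j+1}(v)-Q_j(v)$ are distributed as $d+1$ independent standard exponentials divided by their sum. By Bernstein's and Chernoff's inequalities, for any fixed $f$ with $|f|\le1$, w.o.p.
$$\max_jq_j\le\frac\Lambda d,\qquad \sum_jf(j)\Big(q_j-\frac1{d+1}\Big)=O\Big(\frac\Lambda{\sqrt d}\Big),\qquad \Big|\Big\{j:q_j<\frac1{\lambda d}\Big\}\Big|\le\frac{3d}\lambda.\tag{3}$$
In particular, w.o.p. $Q_j=j/(d+1)+O(\Lambda/\sqrt d)$.

Let $\sigma_v$ be the sign of $X_v-1/2$, and let $T_v$ be the half of $[0,1]$ containing $X_v$.

**Lemma 5.** *Let $A\subseteq V$ with $|A|\ge d$, and let $1/d\le b\le1$.*

*(i) Suppose each $f_v$ is an $O(1)$-bounded function of the labels in $N[v]$, and w.o.p. $f_v=O(b)$. Then w.o.p.*
$$\sum_{v\in A}(f_v-\mathbb Ef_v)=O\big(\Lambda b\sqrt{d|A|}\big).$$

*(ii) For a function $\varphi$ with $|\varphi|\le1$, put*
$$\varphi_v=\varphi(X_v,D(v)),\qquad\psi_v=2\int_{T_v}\varphi(x,D_v(x))\,dx .$$
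*Then $\mathbb E\psi_v=\mathbb E\varphi_v$. If w.o.p. each function $x\mapsto\varphi(x,D_v(x))$ has support of measure $O(b)$, then w.o.p.*
$$\sum_{v\in A}(\varphi_v-\psi_v)=O\big(\Lambda\sqrt{b|A|}\big).$$

*Proof.* For (i), truncate $f_v$ at $O(b)$, which changes its mean by $e^{-\Omega(\Lambda)}$. Each label affects at most $d+1$ of the functions. Finner's inequality and Hoeffding's lemma give
$$\mathbb E\exp\Big(\theta\sum_{v\in A}(f_v-\mathbb Ef_v)\Big)\le\exp\big(O(\theta^2db^2|A|)\big),$$
and the tail bound follows.

For (ii), condition on all signs and on the labels of the positive vertices. No edge of $H$ joins two negative vertices. Hence the variables $\varphi_v$ for negative $v$ are conditionally independent, with means $\psi_v$. W.o.p. their conditional variances are all $O(b)$, so Bernstein's inequality applies. The positive vertices are handled symmetrically, since all edges between them lie in $H$. ∎

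Put $\operatorname{disc}=\sup_{0\le\tau\le1}\big||\{v:X_v<\tau\}|-n\tau\big|$. Part (a) of the next lemma is a version of a result of Fox, Luo and Pham [7].

**Lemma 6.** *W.o.p. the following hold.*

*(a) $|R_j|=\kappa+O(\varepsilon\kappa)$ for all $j$.*

*(b) $\frac1d\sum_{u\in N(v)}g(D(u))=\bar g+O(\varepsilon\kappa)$ for all $v$.*

*(c) $|g(j)|\le2\operatorname{disc}+\varepsilon\sqrt n/2$ for all $j$.*

*(d) For any two vertices $c,c'$, there are at least $d/\lambda^3$ indices $j\in[0.1d,0.2d]$ for which $R_j$ contains distinct vertices $u\in N(c)$ and $u'\in N(c')$.*

*Proof.* **(a)** Take $\varphi(x,i)=\mathbf 1[i=j]$ and $b=\Lambda/d$. By (3), Lemma 5(ii) applies, and Lemma 5(i) applies to $\psi_v$. Thus $|R_j|=n/(d+1)+O(\Lambda^2\sqrt\kappa)$.

**(b)** Let $\chi_r(j)=e^{2\pi irj/(d+1)}$ for $1\le r\le d$. We claim that, for $A=V$ or $A=N(v)$, w.o.p.
$$\sum_{u\in A}\chi_r(D(u))=O\big(\Lambda^2\sqrt{|A|}\big).\tag{4}$$
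Apply Lemma 5(ii) with $\varphi(x,j)=\chi_r(j)$ and $b=1$, treating real and imaginary parts separately. Put $\beta=\frac2{d+1}\sum_{j<d/2}\chi_r(j)$. Since $\sum_j\chi_r(j)=0$, (3) gives $\psi_u+\beta\sigma_u=O(\Lambda/\sqrt d)$ w.o.p., and this variable has mean zero. Lemma 5(i), together with Hoeffding's inequality for $\sum\sigma_u$, proves (4).

Regard $g$ as a function on $\mathbb Z_{d+1}$ and write $g=\bar g+\sum_{r=1}^d\hat g(r)\chi_r$. We have $g(j+1)-g(j)=|R_j|-n/(d+1)$, also for $j=d$. So (4) with $A=V$ gives
$$\hat g(r)=O\left(\frac{\Lambda^2\sqrt n}{\min(r,\,d+1-r)}\right).$$
Applying (4) with $A=N(v)$, the error in (b) is $O(\lambda\Lambda^4\sqrt\kappa)=O(\varepsilon\kappa)$.

**(c)** Fix $j\ge1$, and put
$$\tau=\frac j{d+1},\qquad y_v=\frac1d\sum_{u\in N(v)}\big(\mathbf 1[1-X_u<\tau]-\tau\big).$$
By Bernstein's inequality and a union bound over a grid, w.o.p. every interval of length $O(\Lambda/\sqrt d)$ contains its expected number of the points $1-X_u$, $u\in N(v)$, up to $O(\Lambda d^{1/4})$. Applying this to the interval between $\tau$ and $Q_j(v)$ gives Bahadur's expansion [1]:
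$$Q_j(v)=\tau-y_v+O(\Lambda d^{-3/4}).$$

Take $\varphi(x,i)=\mathbf 1[i<j]-\mathbf 1[x<\tau]$. Then $\mathbb E\varphi_v=0$, Lemma 5(ii) applies with $b=\Lambda/\sqrt d$, and
$$\psi_v=Q_j(v)-\tau+\sigma_v\big(|Q_j(v)-\tfrac12|-|\tau-\tfrac12|\big).$$

Partition $V$ into $\lceil\sqrt d\rceil$ parts with as few edges inside parts as possible. Each vertex has at most $\sqrt d$ neighbours in its own part. Define $y'_v$ by omitting these neighbours from the sum defining $y_v$. W.o.p. $y'_v-y_v=O(\Lambda d^{-3/4})$. Writing $h_v=|\tau-y_v'-\frac12|-|\tau-\frac12|$, we obtain
$$\psi_v=-y_v+\sigma_vh_v+\rho_v,$$
where $\mathbb E\rho_v=0$ and w.o.p. $\rho_v=O(\Lambda d^{-3/4})$. By Lemma 5(i), $\sum\rho_v=O(\Lambda^2d^{-1/4}\sqrt n)$.

For a part $P$, the numbers $h_v$ with $v\in P$ depend only on labels outside $P$, and w.o.p. they are $O(\Lambda/\sqrt d)$. Hoeffding's inequality gives $\sum_{v\in P}\sigma_vh_v=O(\Lambda^2\sqrt{|P|/d})$. Summing over the parts again gives $O(\Lambda^2d^{-1/4}\sqrt n)$. Therefore
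$$g(j)=\big(|\{v:X_v<\tau\}|-n\tau\big)-\sum_vy_v+O(\Lambda^2d^{-1/4}\sqrt n).$$
By regularity, $\sum_vy_v=|\{u:1-X_u<\tau\}|-n\tau$. This proves (c).

**(d)** Fix disjoint sets $A\subseteq N(c)$ and $A'\subseteq N(c')$ of size $\lfloor d/2\rfloor$. Condition on the signs and on the labels of the positive vertices. This determines all $Q_j(v)$ below $1/2$. W.o.p. each of $A,A'$ contains at least $d/5$ negative vertices. W.o.p. also, for every $v$, the spacings with $j\le0.2d$ lie below $1/2$, and at most $3d/\lambda$ of them are shorter than $1/(\lambda d)$.

The degrees of the negative vertices are now independent, with $\Pr(D(v)=j)=2q_j(v)$ for $j\le0.2d$. For all but $12d/\lambda$ of these indices, at least half the negative vertices in each of $A,A'$ have $q_j\ge1/(\lambda d)$. For each such index, $R_j$ contains negative vertices of both sets with probability $\Omega(\lambda^{-2})$. So the expected number of successful indices in $[0.1d,0.2d]$ is $\Omega(d/\lambda^2)$. This number depends on at most $d$ labels, each changing it by at most one. McDiarmid's inequality finishes the proof. ∎

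## 4. Large degrees: the correction

**Proposition 7.** *If $e^{\sqrt{\log n}}\le d\le n^{0.81}$, then $G$ has an irregular weighting with integer weights in $[-3,\kappa+3]$.*

We start with weight about $\kappa$ on $H$ and about $0$ elsewhere, and assign distinct target sums. Errors are passed first to vertices called anchors, and then to a small set of centres. Finally, exchanges of sums cancel the errors at the centres.

### 4.1. Anchors and centres

Choose further independent uniform variables $U_v\in[0,1]$. By *reflection* we mean the symmetry $(X,U)\mapsto(1-X,1-U)$. It exchanges $H$ with its complement in $G$, and $D$ with $d-D$.

Let $\omega>0$ be a small absolute constant. Call $v$ a *low anchor* if
$$X_v<\tfrac12-\omega,\qquad\tfrac14\le U_v-X_v\le1-\omega .\tag{5}$$
Call it a *high anchor* if the reflected conditions hold. Let $N^+(v)$ be the set of low anchors joined to $v$ by edges outside $H$. Let $N^-(v)$ be the set of high anchors joined to $v$ by edges of $H$.

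Let $\alpha(z)$ be the probability that $v$ is a low anchor with $X_v<z$. This function is concave, so $\alpha(z)\ge z\alpha(1)\ge z/5$ for small $\omega$. Set $p(x,u)=0$ if $(x,u)$ satisfies (5), and $p(x,u)=(u-x)_+/\alpha(1-x)$ otherwise. Then $0\le p\le5$. Define
$$\Phi(y)=\int_0^{1-y}\!\!\int_0^1p(x,u)\,du\,dx .$$
For $\omega=0$ we have $\alpha(z)=3z/4-z^2/2\ge z/2$ on $[0,\frac12]$, and $\alpha(z)=1/4$ on $[\frac12,1]$. In that case
$$\Phi(0)\le\frac12\cdot\frac{1/32}{1/4}+\int_0^{1/2}\frac{z^2/2}{z/2}\,dz=\frac3{16}.$$
By bounded convergence, we may fix $0<\omega<1/100$ such that $0\le\Phi\le1/5$. Put
$$\xi_v=\begin{cases}U_v-X_v-\Phi(X_v)&\text{for a low anchor},\\ U_v-X_v+\Phi(1-X_v)&\text{for a high anchor}.\end{cases}$$
Then $1/20\le|\xi_v|\le1-\omega$. The sign is positive for low anchors and negative for high anchors.

Before choosing any labels, fix a set $S_0$ in which every vertex has between $\lambda^3$ and $3\lambda^3$ neighbours. A random set of density $2\lambda^3/d$ has this property with high probability. Double counting gives $|S_0|\le3\lambda^3\kappa$.

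The set of *centres* is $S=\{c\in S_0:|X_c-\frac12|\le\omega\}$. Centres are not anchors. Each anchor that has a neighbour in $S$ chooses one independently and uniformly at random. The anchor is then a *leaf* of that centre, and the edge between them is its *stem*. Stems of low anchors lie outside $H$, and stems of high anchors lie in $H$.

**Lemma 8.** *There is an outcome satisfying Lemma 6, the following statements, and the reflections of (B), (C) and (D).*

*(A) For all $j$, $v$ and $x\in[0,1]$,*
$$|g(j)|\le\varepsilon\sqrt n,\qquad D(v)=dX_v+O(\Lambda\sqrt d),\qquad |\{u\in R_j:U_u<x\}|=x\kappa+O(\varepsilon\kappa).$$

*(B) Every vertex is adjacent to a centre and to at least $d/6$ low anchors. If $1-X_v\ge\lambda^3/d$, then $|N^+(v)|\ge d(1-X_v)/100$.*

*(C) For every low anchor $u$, summing over the non-anchors $v$ with $u\in N^+(v)$,*
$$\sum_v\frac1{|N^+(v)|}=\widetilde O(1),\qquad\sum_v\frac{(U_v-X_v)_+}{|N^+(v)|}=\Phi(X_u)+\widetilde O(\delta).$$

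*(D) If $N^-(v)=\emptyset$, then $D(v)\le\lambda^4$. For $1\le j\le\lambda^4$, at least $\delta\kappa/4$ vertices $v\in R_j$ have $U_v<\delta$ and $N^-(v)\ne\emptyset$.*

*(E) For each centre, the sum of $\xi_v$ over its leaves is $O(\delta d)$.*

*(F) For any distinct centres $c,c'$, there are at least $d/\lambda^{10}$ indices $j\in[0.1d,0.2d]$ for which $R_j$ contains a leaf $u$ of $c$ with $U_u\in[0.5,0.6]$ and a leaf $u'$ of $c'$ with $U_{u'}\in[0.8,0.9]$.*

*Proof.* We condition on the labels being unusually evenly spread. Let $\mathcal B$ be the event that $\operatorname{disc}\le\varepsilon\sqrt n/4$ and that each interval $[i/d,(i+1)/d]$ contains between $\kappa/2$ and $2\kappa$ labels $X_v$.

Put $k=\lfloor d^{1/60}\rfloor$. The event that exactly $\lfloor in/k\rfloor$ labels lie below $i/k$ for every $i\le k$ specifies a mode of a multinomial distribution. Its probability is therefore at least $(n+1)^{-k}=e^{-o(\Lambda)}$. Given this event, DKW in each of the $k$ bins shows that $\operatorname{disc}=O(\lambda\sqrt{n/k})=o(\varepsilon\sqrt n)$ with high probability. The second condition in $\mathcal B$ holds w.o.p. Hence $\Pr(\mathcal B)\ge e^{-o(\Lambda)}$.

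Consequently, every w.o.p. event has probability $1-o(1)$ given $\mathcal B$. We show that all the required statements have probability $1-o(1)$ given $\mathcal B$. Below, "w.o.p." refers to the unconditioned space.

The event $\mathcal B$ depends only on the set of labels. Given that set, the labels are assigned to the vertices by a uniform permutation. Apply hypergeometric Chernoff bounds to intervals with endpoints in $\frac1d\mathbb Z$. With probability $1-o(1)$ given $\mathcal B$, we obtain
$$\tfrac14|A||I|-\lambda^2\le|\{u\in A:X_u\in I\}|\le4|A||I|+\lambda^2\tag{6}$$
for every interval $I\subseteq[0,1]$ and every set $A$ of the form $N(v)$ or $N(v)\cap S_0$. Conditioning on $X$ does not affect the variables $U_v$.

**(A)** This follows from Lemma 6(a),(c), Hoeffding's inequality, and DKW applied to the $U_u$ in each $R_j$.

**(B)** By (6), every vertex is adjacent to a centre. The count of low anchors holds w.o.p. because $\alpha(1)\ge1/5$. Write $z_v=1-X_v$. If $z_v\ge\lambda^3/d$, then (6) gives at least $dz_v/20$ neighbours with label below $z_v/4$. Given $X$, each is independently a low anchor with probability at least $1/4$. Apply Chernoff's inequality.

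**(C)** In the first sum, the vertices with $z_v<\lambda^3/d$ contribute $O(\lambda^3)$ by (6). Each dyadic range of larger $z_v$ contributes $O(1)$ by (6) and (B).

For the second sum, Hoeffding's inequality gives, w.o.p., $|N^+(v)|=d\alpha(z_v)+O(\Lambda\sqrt d)$ for all $v$, and
$$\frac1d\sum_{v\in N(u)}p(X_v,U_v)\,\mathbf 1[X_v<1-X_u]=\Phi(X_u)+O(\Lambda/\sqrt d).$$
The terms with $z_v\ge\delta$ in this sum and in (C) agree up to a factor $1+O(\delta)$. The remaining terms contribute $O(\delta)$ here, by (6). They contribute $\widetilde O(\delta)$ in (C), since $(U_v-X_v)_+\le z_v$.

**(D)** If $N^-(v)=\emptyset$, the reflection of (B) gives $X_v<\lambda^3/d$. Then (6) gives $D(v)\le\lambda^4$.

Now fix $X$ and $1\le j\le\lambda^4$. Every $v\in R_j$ has $X_v\le5\lambda^4/d$ by (6). Choose one $H$-neighbour for each such $v$. It is a high anchor with probability at least $2/3$, independently of $U_v$. By (6), each vertex is chosen $O(\lambda^4)$ times. Count the $v\in R_j$ for which $U_v<\delta$ and the chosen neighbour is a high anchor. This count has mean at least $\delta\kappa/2$. It depends on $O(\kappa)$ variables, each changing it by $O(\lambda^4)$. Apply McDiarmid's inequality.

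**(E)** In the unconditioned space, fix the labels on $S_0$ and a centre $c$. The contributions of the vertices in $N(c)\setminus S_0$ are independent and bounded, and have mean zero by reflection. Their sum is $O(\Lambda\sqrt d)$ w.o.p. The other neighbours contribute $O(\lambda^3)$.

**(F)** Fix $X$, and choose $u,u'$ for each index supplied by Lemma 6(d). Their labels lie in $[0.1-o(1),\,0.2+o(1)]$. So the stated ranges for $U_u,U_{u'}$ make them low anchors. Each index therefore succeeds with probability at least $(30\lambda^3)^{-2}$, independently of the others. Apply Chernoff's inequality. ∎

Fix an outcome as in Lemma 8. The rest of the proof is deterministic.

### 4.2. Initial weights and targets

If $d\le\sqrt n$, start with the real weights $\kappa\mathbf 1_H(e)$, and put $t_0=0$. If $d>\sqrt n$, start with
$$\kappa\mathbf 1_H(uv)+\frac{g(D(u))+g(D(v))}d,$$
and put $t_0=\lfloor\bar g\rfloor$. Round to an integer weighting $w_0$, changing each sum by at most $2$.

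By (A), we have $|g|\le\varepsilon\kappa$ in the first case and $|g|\le\varepsilon d$ in the second. Using Lemma 6(b) in the second case, both cases give
$$|w_0(e)-\kappa\mathbf 1_H(e)|\le2,\qquad w_0(v)=t_0+\kappa D(v)+g(D(v))+O(\varepsilon\kappa).\tag{7}$$

Order the vertices by $D(v)$, and within each $R_j$ by $U_v$, with the following exception. For $1\le j\le\lambda^4$, put the vertices counted in (D) first in $R_j$. Likewise, put the vertices counted in the reflection of (D) last in $R_{d-j}$.

Assign the targets $t(v)=t_0,\,t_0+1,\,\dots,\,t_0+n-1$ in this order. If their total is odd, increase the largest target by one. By (A), the position of $v$ within its class is $\kappa U_v+O(\delta\kappa)$. Hence (7) gives
$$\Delta_v:=t(v)-w_0(v)=\kappa(U_v-X_v)+O(\delta\kappa).\tag{8}$$

Call $v$ *stuck* if $\Delta_v<0$ and $N^-(v)=\emptyset$, or if $\Delta_v>0$ and $N^+(v)=\emptyset$. We claim that every stuck vertex satisfies
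$$\Delta_v=O(\delta\kappa)\quad\text{and}\quad|\Delta_v|\le d/6.\tag{9}$$

Suppose $\Delta_v<0$; the other case is symmetric. Since $X_v<\lambda^3/d$, the first bound follows from (8). It implies the second bound if $d>\sqrt n$.

If $d\le\sqrt n$, let $j=D(v)\le\lambda^4$, so that $w_0(v)\le\kappa j+2$. For $j=0$ we get $\Delta_v\ge-2$. For $j\ge1$, our ordering gives
$$t(v)\ge\frac{nj}{d+1}-\varepsilon\kappa+\frac{\delta\kappa}4>\kappa j+2,$$
contradicting $\Delta_v<0$. This proves (9).

### 4.3. Preparing the switches

Call $v$ *mobile* if $D(v)\in[0.1d,0.2d]$ and $U_v\in[0.5,0.9]$. Mobile vertices are low anchors. The targets of the mobile vertices of $R_j$ form an interval $I_j$ of $(0.4+o(1))\kappa$ integers. Under any permutation of these targets, every mobile vertex satisfies
$$(0.3-o(1))\kappa\le t(v)-w_0(v)\le(0.8+o(1))\kappa.\tag{10}$$

Identify $S$ with $\mathbb Z_N$, where $N=|S|$. Form a directed multigraph with the arcs $(c,c\pm2^i)$ for $1\le2^i<N$. Each centre is incident with $O(\lambda)$ arcs. For every $A\subseteq S$,
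$$\text{at least }\tfrac12\min(|A|,N-|A|)\text{ arcs leave }A,\text{ and equally many enter it.}\tag{11}$$
Indeed, averaging gives an $x$ with $|(A+x)\setminus A|\ge|A|(1-|A|/N)$. Writing $x$ in binary bounds the left side by $\sum_i|(A+2^i)\setminus A|$.

A *switch* for an arc $(c,c')$ is a pair $(u,u')$ as in (F). For each arc choose

- $h=\lfloor d/\lambda^{12}\rfloor$ *coarse* switches, and
- ten *fine* switches of *value* $b$ for each $b\in\{1,2,4,\dots\}$ with $b\le\kappa/10$.

We choose all switches vertex-disjointly and greedily. At any time only $O(\lambda(h+\lambda))=o(d/\lambda^{10})$ leaves of a given centre have been used. So at least $d/(2\lambda^{10})$ classes $R_j$ still offer a switch for any given arc.

When choosing a fine switch, take an available class containing the fewest fine switches. There are $O(N\lambda^2)=\widetilde O(\kappa)$ fine switches in total. Each class therefore receives at most $1+\widetilde O(\kappa/d)=O(\delta\kappa)$ of them.

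Now permute the targets within each $I_j$ so that each fine switch of value $b$ has $t(u')-t(u)=b$. This can be done greedily, since $b\le\kappa/10$ and only $O(\delta\kappa)$ positions are needed. Give the other mobile vertices the remaining targets in their previous order. Their targets change by $O(\delta\kappa)$.

Thus (8) still holds outside the fine switches, and every coarse switch satisfies
$$\kappa/10\le t(u')-t(u)\le\kappa/2 .$$
For each arc, the subset sums of the fine differences include every integer in $[0,\kappa/2]$. Adding coarse differences one at a time, we obtain:
$$\text{every integer in }[0,h\kappa/10]\text{ is a subset sum of the arc's switch differences.}\tag{12}$$

### 4.4. Correcting the sums

**Step 1: non-anchors.** For each non-anchor $v$ that is not stuck, distribute $\Delta_v$ equally over its edges to $N^+(v)$ if $\Delta_v>0$, and over its edges to $N^-(v)$ if $\Delta_v<0$. This raises only edges outside $H$ and lowers only edges of $H$. By (8), (B) and its reflection, each edge changes by $O(\delta\kappa)$.

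For a stuck non-anchor, distribute $\Delta_v$ equally over all its edges to low anchors. By (9), each such change is $O(\delta\kappa/d)$ and has absolute value at most $1$.

These changes are supported on the bipartite graph between non-anchors and anchors. Round them, changing each sum by less than $1$. Since targets are integers, every non-anchor now has exactly its target sum. By (8) and (C), the sum of a low anchor $u$ has changed by $\kappa\Phi(X_u)+\widetilde O(\delta\kappa)$. For a high anchor the change is $-\kappa\Phi(1-X_u)+\widetilde O(\delta\kappa)$.

**Step 2: anchors.** Change each stem so that its anchor reaches its target. For an anchor $v$ outside the fine switches, the change is $\kappa\xi_v+\widetilde O(\delta\kappa)$. Each centre has $O(\lambda^2)$ leaves in fine switches, and each of their stems changes by $O(\kappa)$. By (E), the *excess* $e_c=w(c)-t(c)$ of each centre satisfies
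$$e_c=\widetilde O(\delta\kappa d).\tag{13}$$
All other vertices have their target sums. The total excess is $\widetilde O(\delta\kappa n)$. It is even, because both $\sum_vw(v)$ and $\sum_vt(v)$ are even.

**Step 3: making the total excess zero.** By (B), there are at least $n/6$ low anchors, and they induce a subgraph of minimum degree at least $d/6$. This subgraph has a matching of size $\Omega(n)$. Its edges lie outside $H$ and still have their weights from $w_0$.

Adding $x\ge0$ to a matching edge and subtracting $x$ from the stems of its ends preserves all anchor sums. It reduces the total excess by $2x$. If the total excess is positive, remove it in this way, spreading the integer amounts as evenly as possible over the matching. Each amount is $\widetilde O(\delta\kappa)$. If the total excess is negative, use high anchors and reverse the signs. Now $\sum_ce_c=0$, and (13) still holds.

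**Step 4: cancelling the excesses.** Let $(u,u')$ be a switch for the arc $(c,c')$, with $b=t(u')-t(u)$. To *use* it, add $b$ to the stem $cu$ and subtract $b$ from the stem $c'u'$. This exchanges the sums of $u$ and $u'$, and transfers $b$ units of excess from $c'$ to $c$.

By (12), each arc can transfer any integer amount from $0$ to $\lfloor h\kappa/10\rfloor$. The arcs act independently, since the switches are disjoint. As $\delta$ is smaller than every fixed power of $1/\lambda$, (13) gives
$$\lfloor h\kappa/10\rfloor\ge2\max_c|e_c| .$$
For every $A\subseteq S$ we also have
$$\Big|\sum_{c\in A}e_c\Big|\le\min(|A|,N-|A|)\max_c|e_c|.$$
By (11) and the integral max-flow min-cut theorem, there are transfers within these capacities that make every excess zero. Use the corresponding switches. The vertex sums are now a permutation of the targets, so they are distinct.

**The final weights.** The stem of a non-mobile low anchor has weight $\kappa\xi_v+o(\kappa)$. The stem of a high anchor has weight $\kappa(1+\xi_v)+o(\kappa)$. By (10) and $0\le\Phi\le1/5$, the stem of a mobile vertex has weight between $(0.1-o(1))\kappa$ and $(0.8+o(1))\kappa$. Thus all stems have weights in $[0,\kappa]$.

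Every other edge started within $2$ of $0$ or $\kappa$. It was either changed by at most $1$, or moved by $o(\kappa)$ toward $\kappa/2$. All weights therefore lie in $[-3,\kappa+3]$, proving Proposition 7. ∎

**Proof of Theorem 1.** If $d\le e^{\sqrt{\log n}}$, add $1$ to every weight in Proposition 3. This gives $s(G)\le\lceil n/d\rceil+10$. Otherwise add $4$ to every weight in Proposition 7. This gives $s(G)\le n/d+7$. ∎
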